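\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\begin{document}

\title[Multiplicative functions to large moduli]{Multiplicative Function Mean Values:\\ Progressions to Large Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Statement of results}

The theorems of Wirsing and Hal\'asz, with their extension by Elliott \cite{E}, determine the mean value of a multiplicative function over the integers up to $x$. Applications often require the mean value over a residue class, and the question is then how large the modulus may be. For general functions the known range ends a little beyond $x^{1/2}$.

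This paper reaches $x^{1-\eps}$, the range of the Elliott--Halberstam conjecture \cite{EH}, for a fixed residue class. Nothing is assumed of the function except a bound on its size. For functions in the unit disc, the exponent of the logarithm in the error term is best possible.

Throughout, $a$ is a fixed non-zero integer and the moduli $q$ are prime to $a$. We write $L=\log x$, $\tau$ for the divisor function, and $q\sim Q$ for $Q<q\le 2Q$. Set
\[
S(f;q)=\sum_{\substack{n\le x\\ n\equiv a\ (\mathrm{mod}\ q)}}f(n),\qquad
\Theta(f)=\max_{2\le y\le x}\exp\Big(\sum_{y<p\le x}\frac{|f(p)|-1}{p}\Big).
\]
Thus $\Theta(f)\ge1$, with equality if $|f|\le 1$.

\begin{theorem}\label{t1}
Let $A,C,\eps$ be positive. There is a $B=B(A,C)\ge A$ with the following property. Let $x$ be large, $Q\le x^{1-\eps}$, and let $f$ be multiplicative with $|f|\le\tau^C$. Then all but $O(QL^{-A})$ of the moduli $q\le Q$ satisfy
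\[
\Big|S(f;q)-\frac{q_0}{q}S(f;q_0)\Big|\le\frac{x\,\Theta(f)}{q\,(\log x)^{1-\eps}},
\]
where $q_0$ is the largest divisor of $q$ having no prime factor above $L^B$. All constants depend only on $a,A,C,\eps$.
\end{theorem}

\noindent\emph{Remark}. In particular, if $|f|\le1$ then all but $O(QL^{-A})$ primes $q$ in $(L^B,Q]$ satisfy
\[
\sum_{\substack{n\le x\\ n\equiv a\ (\mathrm{mod}\ q)}}f(n)=\frac1q\sum_{n\le x}f(n)+O\Big(\frac{x}{q(\log x)^{1-\eps}}\Big).
\]
The error cannot be replaced by $o(x/(qL))$, for a reason identified in \cite{GS}. Take $a=1$ and $Q=x^{1/3}$. Let $f(p)=1$ if $x/2<p\le x$ and $p-1$ has a prime factor in $(Q/2,Q]$, and let $f$ vanish on all other prime powers. The Brun--Titchmarsh inequality gives $\sum_{n\le x}f(n)\ll x/L^2$. The Bombieri--Vinogradov theorem gives $S(f;q)\gg x/(qL)$ for almost all primes $q$ in $(Q/2,Q]$.

The customary measure of equidistribution is
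\[
\cE(f;q)=S(f;q)-\frac1{\varphi(q)}\sum_{n\le x,\ (n,q)=1}f(n).
\]

\begin{theorem}\label{t2}
Uniformly for $Q\le x^{1-\eps}$ and multiplicative $f$ with $|f|\le \tau^C$,
\[
\sum_{q\sim Q}|\cE(f;q)|\ll\frac{x\,\Theta(f)}{(\log x)^{1-\eps}}+\sum_{q\le\exp((\log\log x)^3)}|\cE(f;q)|.
\]
Suppose further that $f$ is completely multiplicative, that $|f|\le1$, and that the corresponding discrepancy up to $y$ is $O(y/\log y)$, uniformly over $y\ge2$ and all reduced classes to all moduli. Then
\begin{equation}\label{EH}
\sum_{q\sim Q}|\cE(f;q)|\ll x(\log x)^{-1+\eps}.
\end{equation}
\end{theorem}

\noindent\emph{Remark}. For the classical functions the sum over small moduli is known to be negligible. Thus \eqref{EH} holds for the M\"obius function. For the $k$-fold divisor function the bound is $xL^{k-2+\eps}$, against the trivial $xL^{k-1}$.

\begin{theorem}\label{t3}
Let $g$ be multiplicative, $0\le g\le\tau^C$. Suppose that for some $c>0$ and every $b$ in $(0,1)$,
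\[
\liminf_{y\to\infty}\frac1{(1-b)\log y}\sum_{y^b<p\le y}\frac{g(p)\log p}{p}\ge c.
\]
Let $f$ be multiplicative with $|f|\le g$, and let $Q\le x^{1-\eps}$. Then, with $A,B$ as in Theorem \ref{t1}, all but $O(QL^{-A})$ primes $q$ in $(L^B,Q]$ satisfy
\[
\frac{S(f;q)}{S(g;q)}=\frac{\sum_{n\le x}f(n)}{\sum_{n\le x}g(n)}+O\big((\log x)^{-\min(c,1)+\eps}\big).
\]
\end{theorem}

The quotient on the right is the one evaluated in \cite[Theorem 4]{E}. That theorem therefore remains true with both of its sums confined to the progression.

\section{Background}

The general study of multiplicative functions on progressions goes back to a series of papers of Elliott, beginning with \cite{E87}. Green \cite{G} passed the square root, treating almost all prime moduli up to $x^{20/39-\eps}$. Granville and Shao \cite{GS} admitted composite moduli, and the comparison of $q$ with $q_0$ is theirs. Under the hypotheses of the second part of Theorem \ref{t2} they proved \eqref{EH} for $Q\le x^{1/2-\eps}$ with a maximum over the classes \cite[Corollary 1.1]{GS}, and for $|a|\ll Q\le x^{20/39-\eps}$ \cite[Theorem 1.8]{GS}. Fouvry and Radziwi{\l}{\l} \cite{FR} reached $x^{17/33-\eps}$; see also Wright \cite{Wr}. For functions supported on smooth numbers, Drappeau, Granville and Shao \cite{DGS} reached $x^{3/5-\eps}$. Beyond $x^{1/2}$ these arguments rest on Kloosterman sums or fractions.

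A different method, descended from the divisibility graphs of Helfgott and Radziwi{\l}{\l} \cite{HR} and Pilatte \cite{P}, was introduced in the OpenAI preprints \cite{O1,O2}. It has been applied to shifted convolutions by Walsh \cite{W}, L\"u, Wang and Wu \cite{LWW}, Lichtman \cite{Li} and Hughes \cite{H}. The last paper is the closest to this one. It bounds $\sum_{n\le x}\mu(n)f(n+a)$ by $xL^{-1/2+\eps}$ for arbitrary multiplicative $|f|\le1$, and by $xL^{-1+\eps}$ when $f$ agrees with $\mu$ on the large primes. It also has consequences for $\mu$ and the primes in a fixed class to very large moduli \cite[Theorem 12, Corollary 13]{H}. There the cancellation comes from special properties of $\mu$ or of the primes.

We need the following form of that method. Fix $0<\eps<1/10$ and $A\ge1$, and put
\begin{gather*}
B=2A+2,\qquad r=\lceil5B/\eps\rceil,\qquad R=L^B,\\
Z=\exp\big((\log L)^{3/2}\big),\qquad P_0=\exp\big((\log L)^2\big),\qquad P=\exp\big(L^{1/2-\eps}\big).
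\end{gather*}
Let $\cP$ be the set of primes in $(P_0,P]$. Let $\cT$ be the set of $t\sim T$ that are products of $r$ distinct members of $\cP$, the largest exceeding $t^{9/10}$. Call a sequence $(\alpha_m)_{m\sim M}$ \emph{uniform} if, for a fixed $\delta>0$, it can be written $\alpha'+\alpha''$ with
\[
\sum_m|\alpha''_m|^2\ll\frac MZ,\qquad
\sum_{m\equiv c\ (\mathrm{mod}\ s)}\alpha'_mm^{i\nu}\ll Mx^{-\delta}\quad(c\in\mathbb Z,\ s\le R,\ |\nu|\le x^2).
\]

\begin{theorem}\label{t4}
Let $x^{1/2}\le M\le x$ and $T^2\le N\le x^{1/4}$. Let $\alpha$ be uniform, with $\sum|\alpha_m|^4\ll ML^A$. Let $\beta$ and $\gamma$ be bounded sequences, $\beta$ supported on the primes $n\sim N$, and let $w$ be the Dirichlet convolution $\alpha*\beta$. Then
\[
\sum_b\Big|\sum_{t\in\cT}\gamma_t\,w(tb+a)\Big|^2\ll TMNL^{-A}.
\]
\end{theorem}

Theorem \ref{t4} is proved in full in \S\ref{s5}, and no result of the recent preprints is assumed. Its plan is nevertheless that of \cite{O1,O2}: pass to a determinant, dilate by many auxiliary primes, discard states with a poor Diophantine property, and take a high moment. The admissibility of primes as large as $P$, the sorting of integers by bands of primes, and the use of small primes on either side of a correlation appear in \cite{H}.

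Three features allow an arbitrary $f$ with the sharp exponent. The cancellation is drawn from the progressions rather than from $f$. The short factor of $w$ is a single prime, which may be as small as $T^2$. When $f$ has no small factor to offer, Theorem \ref{t4} is applied to a dual sequence, which is uniform whatever $f$ may be.

We use Shiu's theorem \cite{S} in the following form. If $F$ is multiplicative, $0\le F\le\tau^{O(1)}$, $(j,a)=1$, $j\le2x^{1-\eps}$ and $x/Z\le X\le x$, then
\begin{equation}\label{shiu}
\sum_{\substack{h\le X\\ h\equiv a\ (\mathrm{mod}\ j)}}F(h)\ll\frac X{\varphi(j)L}\exp\Big(\sum_{p\le x}\frac{F(p)}p\Big).
\end{equation}
The standard facts about exponential sums and Dirichlet polynomials that we use may be found in \cite{IK}. The symbol $\varpi$ denotes a quantity smaller than every fixed negative power of $L$. Examples are $L^{O(1)}Z^{-c}$ and $Z^{O(1)}P_0^{-c}$, for fixed $c>0$. As usual $e(\theta)=e^{2\pi i\theta}$, $\|\theta\|$ is the distance to the nearest integer, and $\omega$ counts distinct prime factors.

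\section{Proof of Theorem \ref{t1}}

It suffices to treat $q\sim Q\le x^{1-\eps}$ with $\eps<1/10$, and to obtain the error $O(x\Theta(f)L^{-1+4\eps}/q)$. We shall use Theorem \ref{t4} with $A$ replaced by a number $A'\ge\max(A,16)$, large in terms of $A$ and $C$. This fixes $B$ and $r$. Let $\eta$ be the reciprocal of an integer, small in terms of $r,C,\eps$. In this section exponents written $O(1)$ depend only on $C$. Write $q=q_0q_1$.

Put $y_i=\exp(L^{i\eta})$. For $1\le i\le\eta^{-1}-2$ the $i$th \emph{band} consists of the primes in $(y_i,y_{i+1}]$. The sum of $1/p$ over a band is $\eta\log L+O(1)$. Over the primes up to $x$ that lie in no band it is $2\eta\log L+O(1)$.

The \emph{type} of an integer is the set of indices of the bands in which it has a prime factor. There are boundedly many types. We write $1_I$ for the indicator of the integers of type $I$, and $p\in I$ if $p$ lies in a band of $I$. A \emph{band function} is a function $\rho$ with $|\rho|\le1$ whose value at $m$ depends only on the set of band primes dividing $m$. Put $K=L^{\eta/2}$, so that a product of at most $K$ band primes is $x^{o(1)}$.

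Given $|c_q|\le1$ for $q\sim Q$, define
\[
W_{q,\rho}(h)=1_{q\mid h}\,\rho(h/q)-q_1^{-1}1_{q_0\mid h}\,\rho(h/q_0),\qquad W_\rho=\sum_{q\sim Q}c_qW_{q,\rho}.
\]
Since $\sum_{j\sim X}1/j\le1$ for every $X>0$, a band function satisfies $\sum_q|W_{q,\rho}|\le2\tau$.

\begin{lemma}\label{l1}
Let $\rho$ be a band function and $x^{1-\eps/4}\le M\le x$. Let $\beta$ be bounded and supported on band primes $n\sim N$, where $MN\ll x$. Each of the sequences
\[
\textup{(i)}\quad\alpha_m=W_\rho(m),\qquad\qquad\textup{(ii)}\quad\alpha_m=\frac1N\sum_n\beta_nW_\rho(mn-a)\qquad(m\sim M)
\]
is uniform, with $\delta$ depending only on $\eps$, and satisfies $\sum|\alpha_m|^4\ll ML^{16}$.
\end{lemma}

\begin{proof}
The moment bound follows from $\sum_{h\le X}\tau(h)^4\ll X(\log X)^{15}$. In (ii) we also use H\"older's inequality and the fact that an integer has at most $L$ representations $mn$.

By M\"obius inversion $\rho(m)=\sum_{d\mid m}\lambda_d$, where $d$ runs over squarefree products of band primes and $|\lambda_d|\le2^{\omega(d)}$. Let $\rho^*$ be the part with $\omega(d)\le K$. Then $|\rho-\rho^*|\le2^{-K}\tau^3$. In (ii), the moduli $q$ divisible by $n$ contribute $O(\tau(mn-a)/n)$ to $W_\rho(mn-a)$, since for them $q\nmid mn-a$ and $n\mid q_1$. We put these terms, and then those arising from $\rho-\rho^*$, into $\alpha''$. Its mean square is $\ll L^{O(1)}(4^{-K}+y_1^{-2})\ll1/Z$.

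For any class to a modulus $j\le x^{1-\eps/2}$, and $|\nu|\le x^2$,
\begin{equation}\label{weyl}
\sum_{\substack{m\sim M\\ m\equiv c\ (\mathrm{mod}\ j)}}m^{i\nu}=\frac1j\int_M^{2M}u^{i\nu}\,du+O\Big(\frac Mjx^{-2\delta}\Big)
\end{equation}
with $\delta=\delta(\eps)>0$. Indeed, put $X=M/j\ge x^{\eps/4}$. If $|\nu|\le X^{1/2}$, partial summation gives the error $O(1+|\nu|)$. Otherwise the main term is $O(X^{1/2})$. The sum then saves a power of $X$ by the Kusmin--Landau and van der Corput derivative tests, because $|\nu|\le X^{8/\eps}$.

Let $h=m$ in (i), and $h=mn-a$ with $n\nmid q$ in (ii). We have
\[
W_{q,\rho^*}(h)=\sum_{\omega(d)\le K}\lambda_d\big(1_{qd\mid h}-q_1^{-1}1_{q_0d\mid h}\big).
\]
Impose $m\equiv c\pmod s$, where $s\le R$. In (ii) both indicators vanish if $n\mid d$. In every other case they impose on $m$ the same condition modulo $[q_0,s]$, together with one class modulo $q_1d$ and $d$ respectively. Now $q_1d$ is prime to $q_0s$. So either both indicators vanish, or they define single classes whose moduli are in the ratio $q_1:1$ and do not exceed $x^{1-\eps/2}$. The main terms in \eqref{weyl} cancel, leaving $O(|\lambda_d|Mx^{-2\delta}/(qd))$. Since $\sum|\lambda_d|/d\ll L^2$, summation over $d$, $q$ and $n$ gives the bound required of $\alpha'$.
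\end{proof}

\begin{lemma}\label{l2}
Suppose that $f(p^k)=0$ for all band primes $p$ and $k\ge2$. If $j\le2x^{1-\eps}$ and $(j,a)=1$, then for any types $I,J$,
\[
\sum_{\substack{m\ge1\\0<jm+a\le x}}|f1_I|(jm+a)\,1_J(m)\ll\frac x{jL^{2-\eps}}\exp\Big(\sum_{p\in I}\frac{|f(p)|}p+\sum_{p\in J}\frac1p\Big).
\]
\end{lemma}

\begin{proof}
In this proof $p$ runs over band primes. Put $h=jm+a$, $u_p=|f(p)|1_{p\in I}$ and $v_p=1_{p\in J}$. The summand is at most $F(h)G(m)$, where $G(m)=\prod_{p\mid h}u_p\prod_{p\mid m}v_p$, and $F$ is the multiplicative function equal to $1$ on powers of band primes and to $\tau^C$ on other prime powers. Fix $0<\kappa<1$. By \eqref{shiu},
\[
\sum_mF(h)^{1+1/\kappa}\ll(x/j)L^{O_{\kappa,C}(\eta)}.
\]
Next, $G(m)^{1+\kappa}=\sum_{d\mid h,\,d'\mid m}\lambda_d\lambda'_{d'}$. Here $\lambda,\lambda'$ are multiplicative and supported on squarefree products of band primes, with $\lambda_p=u_p^{1+\kappa}-1$ and $\lambda'_p=v_p-1$. Necessarily $(d,jd')=1$, and each such pair selects one class of $m$ modulo $dd'$.

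The terms with $\omega(dd')>K$ total at most $2^{-K}(\tau(h)\tau(m))^{O(1)}$. Their sum over $m$ is $O(\varpi x/j)$, by Cauchy's inequality and \eqref{shiu}. For the other terms we count the class with an error $O(1)$, at a total cost $x^{o(1)}$, and then complete the sum over $d,d'$, at a cost $O(\varpi x/j)$. Since $\sum_{p\mid j}1/p\le L/y_1$,
\[
\sum_mG(m)^{1+\kappa}\ll\frac xj\prod_p\Big(1+\frac{\lambda_p1_{p\nmid j}+\lambda'_p}p\Big)+\frac{\varpi x}j\ll\frac xjL^{O_C(\kappa)}\exp\Big(\sum_p\frac{u_p+v_p-2}p\Big).
\]
Apply H\"older's inequality, choosing first $\kappa$ and then $\eta$ small.
\end{proof}

\noindent\emph{Completion of the proof of Theorem \ref{t1}}. By \eqref{shiu} the integers up to $x/Z$ contribute $O(\varpi x/q)$, so we must estimate
\[
\cD(q)=\sum_{x/Z<h\le x}f(h)W_{q,1}(h-a).
\]
Call an integer \emph{defective} if it is divisible by the square of a band prime. There are $O(x/y_1)$ defective integers of size $O(x)$, so any fixed power of $\tau$ has sum $O(\varpi x)$ over them. By Cauchy's inequality we may therefore make $f$ vanish on them, at a total cost $O(\varpi x)$ over all $q\sim Q$. Then
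\[
\cD=\sum_{I,J}\cD_{I,J},\qquad \cD_{I,J}(q)=\sum_{x/Z<h\le x}f(h)1_I(h)W_{q,1_J}(h-a).
\]

Call the $i$th band \emph{low} if $y_{i+1}\le P$. Call a type $I$ \emph{rich} if it has at least $r+1$ low bands, and then let $i(I)$ be its $(r+1)$th smallest member. Say that $I$ \emph{controls} $J$ if $I$ is rich and $J$ has a member $\ge i(I)+2$. We shall show that
\begin{align}
\cD_{I,J}(q)&\ll x\Theta(f)L^{-1+4\eps}/q&&\text{if neither type controls the other,}\label{rare}\\
\sum_{q\sim Q}|\cD_{I,J}(q)|&\ll xL^{-A-1}&&\text{otherwise.}\label{common}
\end{align}
A quantity satisfying \eqref{common} exceeds $x/(qL)$ for only $O(QL^{-A})$ moduli, so the theorem will follow.

For \eqref{rare} apply Lemma \ref{l2} with $j=q$ and with $j=q_0$. Let $H$ be the quantity under the exponential there. We need $H\le\log\Theta(f)+(1+3\eps)\log L+O(1)$. By definition,
\[
\sum_{y<p\le x}\frac{|f(p)|}p\le\log\Theta(f)+\log L-\log\log y+O(1)\qquad(2\le y\le x).
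\]
There are three cases. In each we ignore $O(r)$ bands, which add only $O_C(r\eta\log L)$ to $H$.
\begin{itemize}
\item If $I$ is rich, put $y=y_{i(I)}$. The primes of $I$ exceed $y$, and those of $J$ do not. The total is at most $\log\Theta(f)+\log L+O(1)$.
\item If $J$ is rich and $I$ is not, then $I$ has at most $r+1$ members. The total is at most $\log L+O(1)$.
\item If neither is rich, the primes of both exceed $P$. The total is at most $\log\Theta(f)+(1+2\eps)\log L+O(1)$.
\end{itemize}
This proves \eqref{rare}.

For \eqref{common}, choose the $c_q$ so that its left side is
\[
\Sigma=\sum_{x/Z<h\le x}f(h)1_I(h)W_{1_J}(h-a).
\]
We use an identity of Ramar\'e's kind. For $I_0\subset I$, let $\pi$ be the indicator of the products of one prime from each band of $I_0$. Let $\omega_i(m)$ count the prime factors of $m$ in the $i$th band. Put $\rho(m)=\prod_{i\in I_0}(1+\omega_i(m))^{-1}$ if the union of $I_0$ with the type of $m$ is $I$, and $\rho(m)=0$ otherwise. This is a band function, and away from the defective integers
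\begin{equation}\label{ram}
1_I=\pi*\rho,\qquad f1_I=(f\pi)*(f\rho),\qquad W_{1_I}=\pi*W_\rho.
\end{equation}

Apply this to the controlling type, selecting its first $r-1$ members and its $(r+1)$th member, $i$ say. Call the resulting pair $\pi,\rho$. Apply it to the other type, selecting one member $\ge i+2$, and call that pair $\pi',\rho'$. If $\pi(t)=1$, then $t\le y_{i+1}^r$, one prime factor of $t$ exceeds $y_i$, and the others are at most $y_{i-1}$. If $\pi'(n)=1$, then $n$ is a prime in $(y_{i+2},\exp(L^{1-\eta})]$. Hence on non-empty dyadic ranges $t\sim T$, $n\sim N$ we have $t\in\cT$ and $T^2\le N\le x^{o(1)}$.

Fourier inversion of a trapezoidal function of $\log h$ gives, for positive integers $h$,
\begin{equation}\label{sep}
1_{x/Z<h\le x}=\int_{\mathbb R}\Phi(\nu)h^{i\nu}\,d\nu,\qquad\int_{\mathbb R}|\Phi|\ll L.
\end{equation}

\emph{Case (i): $I$ controls $J$.} At a cost $O(\varpi x)$, use \eqref{ram} to write $h=tb$ and $h-a=nm$. Split $t,n,m$ into $O(L^3)$ dyadic ranges, in each of which $x/Z\ll MN\ll x$, and then apply \eqref{sep}. We are left with sums
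\begin{equation}\label{form}
\sum_{1\le b\ll x/T}v_b\sum_{t\in\cT}\gamma_t\,w(tb-a),\qquad v_b\ll\tau(b)^{O(1)},
\end{equation}
where $\gamma_t=f(t)\pi(t)t^{i\nu}$, $\beta=\pi'$ and $\alpha=W_{\rho'}$. By Lemma \ref{l1}(i), Theorem \ref{t4} applies, with $-a$ for $a$. Cauchy's inequality gives $\Sigma\ll xL^{O(1)-A'/2}$.

\emph{Case (ii): $J$ controls $I$.} Now factor only $h=nm$, by $f1_I=(f\pi')*(f\rho')$. After a dyadic division and \eqref{sep}, we are left with sums $N\sum_{m\sim M}v_m\overline{\alpha_m}$, where $|v_m|\le\tau(m)^C$, $x/Z\ll MN\ll x$, and
\[
\overline{\alpha_m}=\frac1N\sum_{n\sim N}\beta_nW_{1_J}(mn-a),\qquad\beta_n=f(n)\pi'(n)n^{i\nu}.
\]
By Lemma \ref{l1}(ii), $\alpha$ is uniform. With $w=\alpha*\beta$,
\[
N\sum_m|\alpha_m|^2=\sum_hw(h)W_{1_J}(h-a).
\]
Since $\sum|w(h)|^2\ll xL^{O(1)}$, we may replace $W_{1_J}$ on the right by $\pi*W_\rho$ at a cost $O(\varpi x)$. This gives $O(L)$ sums of the shape \eqref{form}, with $a$ for $-a$. By Theorem \ref{t4}, $N\sum|\alpha_m|^2\ll xL^{O(1)-A'/2}$. Cauchy's inequality gives $\Sigma\ll xL^{O(1)-A'/4}$.

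For large $A'$ we have \eqref{common} in both cases. \qed

\section{Proofs of Theorems \ref{t2} and \ref{t3}}

\noindent\emph{Proof of Theorem \ref{t2}}. Apply Theorem \ref{t1} with $\eps/2$ for $\eps$, and with $A$ large in terms of $C$. By Rankin's method, only $O(\varpi Q)$ moduli $q\sim Q$ have $q_0>\exp((\log L)^3)$. By \eqref{shiu}, these and the exceptional moduli contribute $O(xL^{O_C(1)-A})$.

For the other moduli $\sum_{p\mid q_1}1/p\ll L^{1-B}$, whence
\[
\frac1{\varphi(q)}\sum_{\substack{n\le x\\(n,q)=1}}f(n)=\frac1{q_1\varphi(q_0)}\sum_{\substack{n\le x\\(n,q_0)=1}}f(n)+O\Big(\frac xqL^{O_C(1)-B}\Big).
\]
Thus $\cE(f;q)=\cE(f;q_0)/q_1+O(x\Theta(f)L^{-1+\eps}/q)$. Summing first over $q_1\sim Q/q_0$ proves the first assertion. For the second, split the small moduli into $O((\log L)^3)$ dyadic ranges and apply \cite[Corollary 1.1]{GS}, recalled in \S2. \qed

\noindent\emph{Proof of Theorem \ref{t3}}. Put $G=\exp(\sum_{p\le x}g(p)/p)$. Under our hypothesis, \cite[Theorem 2]{E} states that $\sum_{n\le x}g(n)\gg xG/L$. Taking $b$ close to $1$ in the hypothesis gives $\sum_{p\le y}g(p)/p\ge(c-\eps)\log\log y-O(1)$. Therefore
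\[
\Theta(f)\le\Theta(g)\ll\frac GL\max_{2\le y\le x}(\log y)^{1-c+\eps}\ll GL^{-\min(c,1)+\eps}.
\]
Apply Theorem \ref{t1} to $f$ and to $g$, noting that $q_0=1$. Divide, and replace $\eps$ by $\eps/2$. \qed

\section{Proof of Theorem \ref{t4}}\label{s5}

We may assume that $|\beta|,|\gamma|\le1$ and that $\cT$ is not empty, so that $P_0\le T\le P^r$. The letters $t,t'$, with or without subscripts, denote members of $\cT$.

Fix an even smooth $\psi$ with $0\le\psi\le1$, equal to $1$ on $[-|a|,|a|]$ and supported in $[-2|a|,2|a|]$. Let $\mathfrak M$ be the set of $\vartheta\pmod1$ within $2R/T$ of a fraction with denominator at most $R$, and let $\mathfrak m$ be its complement. Put
\[
\kappa(\Delta,j)=\psi(\Delta/T)\int_{\mathfrak m}e\big(\vartheta(\Delta-aj)\big)\,d\vartheta.
\]
Since $\mathfrak M$ has measure at most $4R^3/T$, for integers $\Delta,j$ we have
\begin{equation}\label{kap}
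|\kappa|\le1,\qquad|\kappa(\Delta,j)|\le1_{\Delta=aj}+4R^3/T,\qquad\sum_\Delta|\kappa(\Delta,j)|\ll R^3.
\end{equation}
The minor arcs will give a form with kernel $\kappa$. We embed it in a graph that is invariant under integer translations, and bound the norm of a random translate.

Put $k=\lceil L^\eps\rceil$, so that $k^r\ge R^5$. Consider pairs $\sigma=(u/n,D)$, where $n\sim N$ is prime, $u$ is an integer, $D$ is a product of $k$ distinct members of $\cP$, and $n\nmid uD$. Put $\lambda\equiv D\bar u\pmod n$, where a bar over an integer denotes its inverse modulo $n$. Call $\sigma$ a \emph{state} if
\begin{equation}\label{good}
\Big\|\frac{\lambda(l_1\bar t_1-l_2\bar t_2)}n\Big\|>T^{-7/10}\quad\text{whenever }t_1\mid D,\ t_2\mid D,\ |l_1|,|l_2|\le T^{3/10},\ l_1t_2\ne l_2t_1.
\end{equation}
Here $0<|l_1t_2-l_2t_1|<n$, and $D$ has at most $k^r$ divisors in $\cT$. So for given $n$ and $D$, condition \eqref{good} fails for only $O(k^{2r}NT^{-1/10})$ classes $\lambda$.

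An \emph{edge} joins states $\sigma=(u/n,dt)$ and $\sigma'=(u'/n',dt')$ if $(t,t')=1$ and
\[
un'-u'n=d\Delta,\qquad\Delta\in\mathbb Z,\quad|\Delta|\le2|a|T.
\]
Then
\begin{equation}\label{next}
n'\equiv\lambda\bar t\Delta\pmod n,
\end{equation}
so $\sigma,t,t',\Delta$ determine $\sigma'$. Give the edge the weight
\[
\cA(\sigma,\sigma')=\overline{\gamma_t}\,\gamma_{t'}\frac{\sqrt{tt'}}{2T}\,\kappa(\Delta,t-t').
\]
With zeros elsewhere, this defines a Hermitian matrix $\cA$, and $|\cA(\sigma,\sigma')|\le|\kappa|$.

\begin{lemma}\label{l3}
Let $(u/n,dt)$ be a state, and let $\Gamma$ be the lattice of all $(u',n')\in\mathbb Z^2$ with $d\mid un'-u'n$. There is a basis of $\Gamma$ in which the vectors with $un'-u'n\ll dT$ and $n'\ll N$ have coordinates $|x_i|\le X_i$, where $X_1X_2\asymp T$ and $X_1,X_2\gg T^{3/10}$.
\end{lemma}

\begin{proof}
Use the norm $\max(|\Delta|/T,|n'|/N)$, where $d\Delta=un'-u'n$. Its unit ball has area $\asymp dT$, and $\Gamma$ has determinant $d$. By Minkowski's theorem there is a basis with norms $\mu_1\le\mu_2$ and $\mu_1\mu_2\asymp1/T$. By Cramer's rule we may take $X_i\asymp1/\mu_i$.

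A vector of norm at most $T^{-7/10}$ has $|\Delta|\le T^{3/10}$ and satisfies \eqref{next}. Condition \eqref{good}, with $l_2=0$, forces $\Delta=0$, and then $n'=u'=0$. So $\mu_1>T^{-7/10}$ and $\mu_2\ll T^{-3/10}$.
\end{proof}

\begin{lemma}\label{l4}
For finitely supported functions $g,g'$ on the states,
\[
\sum_{\textup{edges}}\frac{\cA(\sigma,\sigma')}{dtt'}g_\sigma g'_{\sigma'}\ll\frac{k^rL}R\Big(\sum_\sigma\frac{|g_\sigma|^2}D\Big)^{1/2}\Big(\sum_\sigma\frac{|g'_\sigma|^2}D\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Regard the sum as taken over $d,t,t'$ and $y=u/n$, $y'=u'/n'$, with $g,g'$ vanishing off the states. For given $t$, the sum of $1/t'$ over $(t,t')>1$ is $O(1/P_0)$. By \eqref{kap} and Cauchy's inequality, dropping the condition $(t,t')=1$ therefore costs $O(k^rR^3/P_0)$ times the product of the norms.

The contribution of a fixed $d$ is then
\begin{equation}\label{fixd}
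\frac1d\int_{\mathfrak m}\sum_{\substack{y,y'\\ d\mid un'-u'n}}\psi(\Delta/T)e(\vartheta\Delta)\,\phi(y,\vartheta)\phi'(y',\vartheta)\,d\vartheta,
\end{equation}
where $\phi(y,\vartheta)=\sum_t\overline{\gamma_t}(2Tt)^{-1/2}g_{(y,dt)}e(-a\vartheta t)$, and $\phi'$ is defined similarly. We keep only those $y,y'$ that form a state with some $dt$. We claim that for $\vartheta\in\mathfrak m$ the matrix in \eqref{fixd} has norm $O(TL/R)$.

Divide the rows into cells, according to the class of $y$ modulo $d$ and to intervals of length $dT/N^2$. Each column meets $O(1)$ cells, so it suffices to treat one cell. Apply Lemma \ref{l3} to any one of its members. All its rows, and all the columns that meet it, are among the vectors described there. With a suitable orientation, $\Delta=x_1x_2'-x_2x_1'$.

Write $\psi(\Delta/T)=\int\hat\psi(z)e(z\Delta/T)\,dz$. The trivial bound $O(T)$ for the norm suffices when $|z|>R$. For $|z|\le R$ put $\theta=\vartheta+z/T$. By Dirichlet's theorem there is a reduced fraction with $s\le T/R$ and $|\theta-c/s|\le R/(sT)$. Since $\vartheta\in\mathfrak m$, we have $s>R$. The matrix $e(\theta\Delta)$ is a submatrix of the tensor product of $(e(\theta x_1x_2))_{|x_i|\le X_i}$ with its adjoint. Its norm is at most the squared norm of this last matrix, which is
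\[
\ll\sum_{|j|\le2X_1}\min\big(X_2,\|\theta j\|^{-1}\big)\ll(X_1/s+1)(X_2+s\log s)\ll TL/R.
\]
This proves the claim.

By Parseval's identity, $\int_0^1\sum_y|\phi|^2\,d\vartheta\le T^{-1}\sum_{y,t}|g_{(y,dt)}|^2/t$. Sum \eqref{fixd} over $d$ by Cauchy's inequality. Each state occurs at most $k^r$ times.
\end{proof}

\begin{lemma}\label{l5}
Fix a state $\sigma$, a set $S\subset\cP$ with $|S|\le L$, and a class $\xi_p\pmod p$ for each $p\in S$. For an edge from $\sigma$, let $v$ be the product of the members of $S$ that divide $t'$. Call the edge a \emph{hit} if $v>1$ and $u'+\xi_pn'\equiv0\pmod p$ for every $p\mid v$. Then
\[
\sum_{\textup{edges with }v>1}\frac{|\kappa|}{t'}+\sum_{\textup{hits}}|\kappa|\frac v{t'}\ll L.
\]
\end{lemma}

\begin{proof}
The first sum is $\ll k^rR^3L/P_0$. In the second we treat separately the two terms of the middle bound in \eqref{kap}. There are $O(L^r)$ possible values of $v$.

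Fix $t,t'$ and a prime $p\mid v$. Since $p\nmid d$, the congruence $u'+\xi_pn'\equiv0\pmod p$ does not hold identically on $\Gamma$. By Lemma \ref{l3} it holds for $\ll T(p^{-1}+T^{-3/10})$ edges. For each $v$ the sum of $v/t'$ over its multiples $t'\sim T$ is $O(1)$. So the term $4R^3/T$ contributes $O(k^rL^rR^3P_0^{-3/10})$.

There remain the hits with $\Delta=a(t-t')$. For these, and for $p\mid v$,
\[
(u+\xi_pn)n'\equiv aD\not\equiv0\pmod p,\qquad n'\equiv a\lambda(1-t'\bar t)\pmod n.
\]
Suppose that two such hits share the prime $p$. The first congruence gives $p\mid n_1'-n_2'$. Subtract the two instances of the second, and divide by $p$. Since $|n_1'-n_2'|<n$,
\begin{equation}\label{two}
\Big\|\frac{a\lambda\big((t_1'/p)\bar t_1-(t_2'/p)\bar t_2\big)}n\Big\|<\frac1p.
\end{equation}

If $p$ is the largest prime factor of both $t_1'$ and $t_2'$, then $p>T^{9/10}$ and $|a|t_i'/p\le T^{3/10}$. Now \eqref{good} forces $t_1't_2=t_2't_1$. The $t_i$ divide $D$ and the $t_i'$ are prime to $D$, so the two hits coincide. Hence at most $|S|$ hits have the largest prime factor of $t'$ in $S$. They contribute at most $L$.

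For the other hits write $t'=lp^*$, where $p^*\notin S$ is the largest prime factor and $l\le(2T)^{1/10}$. Fix $t$ and $l$, which determines $v$, and fix $p\mid v$. Put $\theta=a\lambda(l/p)\bar t/n$. By \eqref{two}, the difference $j$ of two admissible values of $p^*$ satisfies $\|\theta j\|<1/p$, and $|j|\le T/l$.

Choose a reduced fraction $c/s$ with $s\le T^{7/10}$ and $|s\theta-c|\le T^{-7/10}$. By \eqref{good}, $|sal/p|>T^{3/10}$, so $s>T^{1/10}$. Among any $s$ consecutive integers $j$, only $O(s/p+1)$ satisfy $\|\theta j\|<1/p$. There are thus $O(Tl^{-1}P_0^{-1/10})$ admissible $p^*$, and they contribute $O(P_0^{-1/10}v/l)$. Summation over $l$, $v$ and $t$ gives $O(k^rL^{r+1}P_0^{-1/10})$.
\end{proof}

Now let the $\xi_p\pmod p$, $p\in\cP$, be independent and uniformly distributed. Call a state \emph{active} if $u+\xi_pn\equiv0\pmod p$ for every $p\mid D$, and let $1_\sigma$ be the indicator of this event.

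\begin{lemma}\label{l6}
There is a number $\Lambda\asymp k^rL/R$ with the following property. Let $\mathcal S$ be any finite set of states, and let $\cA_\xi$ be the restriction of $\cA$ to its active members. If $k+r\ell\le L$, then
\[
\E\operatorname{tr}\cA_\xi^{2\ell}\le|\mathcal S|\Lambda^{2\ell}.
\]
\end{lemma}

\begin{proof}
Say that a function of $\xi$ has \emph{low degree} if it is a linear combination of functions of at most $L$ coordinates. Consider families $F=(F_\sigma)_{\sigma\in\mathcal S}$ of low degree functions with $F_\sigma=1_\sigma F_\sigma$, and put $\|F\|_2^2=\sum_\sigma\E|F_\sigma|^2$. We shall prove that any two such families satisfy
\begin{equation}\label{low}
\Big|\E\sum_{\sigma,\sigma'}\cA(\sigma,\sigma')F_\sigma F'_{\sigma'}\Big|\le\Lambda\|F\|_2\|F'\|_2.
\end{equation}
This suffices. Let $F^{(0)}$ equal $1_{\sigma_0}$ at a state $\sigma_0$ and vanish elsewhere, and let $F^{(j)}=\cA_\xi^jF^{(0)}$. A path of length $j$ involves at most $k+rj$ members of $\cP$, so $F^{(j)}$ has low degree for $j\le\ell$. Taking $F=\overline{F^{(j+1)}}$ and $F'=F^{(j)}$ gives $\|F^{(j+1)}\|_2\le\Lambda\|F^{(j)}\|_2$. The expected trace is the sum of $\|F^{(\ell)}\|_2^2$ over $\sigma_0$.

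To prove \eqref{low}, let $G_\sigma$ be obtained from $F_\sigma$ by giving the $\xi_p$ with $p\mid D$ the values that make $\sigma$ active. It has low degree, and $\|F\|_2^2=\sum_\sigma\E|G_\sigma|^2/D$. Along an edge, let $G_\sigma^{\sigma'}$ be obtained from $G_\sigma$ by giving the $\xi_p$ with $p\mid t'$ the values required by $\sigma'$. Define $G'_{\sigma'}$ and $(G'_{\sigma'})^\sigma$ in the same way. The two states require the same values at the primes of $d$. Hence
\begin{equation}\label{cond}
\E F_\sigma F'_{\sigma'}=\frac1{dtt'}\,\E\,G_\sigma^{\sigma'}(G'_{\sigma'})^\sigma.
\end{equation}

We show that the second substitution changes little on average. Take the Hoeffding decomposition $G_\sigma=\sum_{|S|\le L}G_S$, where $G_S$ depends only on the coordinates in $S$ and has mean zero in each of them. The $G_S$ are orthogonal. Fix an edge, and attach $v$ to $S$ as in Lemma \ref{l5}. The terms with $v=1$ are unchanged by the substitution. Terms with a common $v>1$ remain orthogonal after it, because their sets $S$ differ at a prime not dividing $t'$. Moreover
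\[
\E|G_S^{\sigma'}|^2=v\,\E\big(|G_S|^21_{\rm hit}\big),
\]
where $1_{\rm hit}$ indicates that the edge is a hit for $S$ and $\xi$. There are at most $2^r$ values of $v$, so
\[
\E|G_\sigma^{\sigma'}-G_\sigma|^2\ll\sum_{S:\,v>1}\E\big(|G_S|^2(1+v1_{\rm hit})\big).
\]
Sum over the edges from $\sigma$, applying Lemma \ref{l5} for each $S$ and $\xi$. This gives
\[
\sum_{\sigma'}\frac{|\kappa|}{t'}\,\E|G_\sigma^{\sigma'}-G_\sigma|^2\ll L\,\E|G_\sigma|^2.
\]
By \eqref{kap}, also $\sum_{\sigma'}|\kappa|/t'\ll k^rR^3$. The same bounds hold from the other end of the edges.

By Cauchy's inequality, replacing the expectation on the right of \eqref{cond} by $\E\,G_\sigma G'_{\sigma'}$ changes the sum in \eqref{low} by
\[
\ll\big((k^rR^3L)^{1/2}+L\big)\|F\|_2\|F'\|_2.
\]
This is acceptable because $k^r\ge R^5$. To what remains apply Lemma \ref{l4} for each $\xi$, and then Cauchy's inequality.
\end{proof}

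\begin{lemma}\label{l7}
Let $U(m,n)$ be supported on $m\sim M$ and primes $n\sim N$, with $|U|\le Z$. Put
\[
\cB=\sum_{(t,t')=1}\overline{\gamma_t}\gamma_{t'}\sum_{m,n,m',n'}U(m,n)\overline{U(m',n')}\,\kappa(tmn'-t'm'n,\,t-t').
\]
Then $\cB\ll TL^2R^{-1}\sum|U|^2+\varpi TMN$.
\end{lemma}

\begin{proof}
Let $V_j$ be the sum of $1/d$ over the products $d$ of $j$ distinct members of $\cP$. Since $V_1\asymp\log L$, we have $V_{j-1}\le jV_j\le V_1V_{j-1}$ for $j\le k$. Consequently
\begin{equation}\label{V}
V_k\ll Lk^{-r}V_{k-r},\qquad V_{k-r}\ge1/k!.
\end{equation}
Call a state \emph{integral} if $D\mid u$. Put $F(\sigma)=D^{-1/2}U(u/D,n)$ on the integral states, and $F=0$ elsewhere. Then $\sum|F|^2\le V_k\sum|U|^2$. Set
\[
\cB^*=\sum_{\sigma,\sigma'}\cA(\sigma,\sigma')F(\sigma)\overline{F(\sigma')}.
\]

\emph{Comparison of $\cB$ with $\cB^*$.} Choose a product $d$ of $k-r$ distinct members of $\cP$ with probability $1/(dV_{k-r})$. Then $2T\cB^*/V_{k-r}$ is the sum $\cB$, with each term multiplied by the probability that $(dtm/n,dt)$ and $(dt'm'/n',dt')$ are both states.

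Put $\Delta=tmn'-t'm'n$. There are $O(TMNL^2)$ terms with $\Delta=0$, since for them $mn'=t'b$ and $m'n=tb$ with $b\ll MN/T$. Each has $|\kappa|\le4R^3/T$, so they contribute $O(\varpi TMN)$ to either sum.

In the other terms $0<|\Delta|<N$, so $n\nmid m$, $n'\nmid m'$ and $(tn',t'n)=1$. Given $t,t',n,n',\Delta$, there are $O(M/(TN))$ pairs $m,m'$. Hence the sum of $|\kappa|$ over these terms is $O(R^3TMN)$. The probability that $(d,tt'nn')>1$ is $O(k/P_0)$.

For the remaining $d$ only \eqref{good} can fail. Fix $d,t,t',n,\Delta$. The first pair has $\lambda\equiv\bar m\equiv tn'\bar\Delta\pmod n$, so distinct $n'$ give distinct $\lambda$. Thus \eqref{good} fails for $O(k^{2r}NT^{-1/10})$ values of $n'$. The sum of $|\kappa|$ over the failing terms is $O(k^{2r}T^{-1/10}R^3TMN)$. The second pair is treated symmetrically. Since $|U|\le Z$, we conclude that
\begin{equation}\label{lift}
\cB=2T\cB^*/V_{k-r}+O(\varpi TMN).
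\end{equation}

\emph{Estimation of $\cB^*$.} Let $Y$ be the power of $2$ in $[P^{2k},2P^{2k})$. Let $H$ be the power of $2$, possibly with negative exponent, in $[Y/N^2,2Y/N^2)$. Then $Y/H$ is an integer. Divide the real line into \emph{blocks} $[iH,(i+1)H)$, and place each state at the point $u/n$. An edge has length at most $2|a|P^k/N^2\le H$. Distinct fractions are at least $1/(4N^2)$ apart, so a block and its two neighbours carry a set $\mathcal S$ of at most $25YP^k\le Y^2$ states. Call the block \emph{bad} if the restriction of $\cA$ to the integral members of $\mathcal S$ has norm greater than $3\Lambda$.

Translation by $jY$ preserves blocks, states, edges and weights. The translate of a state is integral exactly when the state is active for the choice $\xi_p=jY$, $p\in\cP$. Denote this choice by $\xi(j)$.

Take $\ell=\lceil5\log Y\rceil\ll L^{1/2}$ and $J=\lceil3M/N\rceil\ge x^{1/4}$. The trace of $\cA_\xi^{2\ell}$ is a sum over at most
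\[
Y^2\big(O(k^rT^2)\big)^{2\ell}=\exp\big(O(L^{1-\eps})\big)
\]
closed paths, each of weight at most $1$ in absolute value. The set of $j$ for which a given path is active is empty or a single residue class. By the Chinese remainder theorem, its proportion in $0\le j<J$ differs by $O(1/J)$ from the probability that the path is active. Lemma \ref{l6} therefore gives
\[
\frac1J\sum_{0\le j<J}\operatorname{tr}\cA_{\xi(j)}^{2\ell}\le Y^2\Lambda^{2\ell}+1.
\]
Apply this to each block in $[0,Y)$. It follows that a proportion $O(Y^23^{-2\ell})=O(Y^{-8})$ of the blocks in $[0,JY)$ are bad.

That interval contains the support of $F$ and consists of $O(MN)$ blocks. The terms of $\cB^*$ with $\sigma$ in a given bad block total at most $Y^4Z^2$. The terms with $\sigma$ in the other blocks total $O(\Lambda\sum|F|^2)$. Hence
\[
\cB^*\ll\Lambda V_k\sum|U|^2+MNZ^2Y^{-4}.
\]
Combine this with \eqref{V} and \eqref{lift}, noting that $k!\le Y$.
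\end{proof}

\noindent\emph{Completion of the proof of Theorem \ref{t4}}. Put $X=MN$. For any sequence $\alpha$ on $m\sim M$, Cauchy's inequality gives
\begin{equation}\label{triv}
\sum_h|w(h)|^2\ll LN\sum_m|\alpha_m|^2,\qquad\sum_t\sum_b|w(tb+a)|^2\ll L^r\sum_h|w(h)|^2.
\end{equation}
The $\alpha_m$ with $|\alpha_m|>Z$ have square sum $O(ML^AZ^{-2})$. By \eqref{triv} they may be discarded, and the sequence stays uniform. So assume that $|\alpha|\le Z$.

Expand the square in the theorem. By \eqref{triv}, the pairs with $(t,t')>1$ contribute $O(\varpi TX)$. For coprime $t,t'$, the pairs $(h,h')=(t'b+a,tb+a)$ are exactly the solutions of $th-t'h'=a(t-t')$. These terms therefore give $\int_0^1\mathcal G(\vartheta)\,d\vartheta$, where
\[
\mathcal G(\vartheta)=\sum_{(t,t')=1}\overline{\gamma_t}\gamma_{t'}\sum_{h,h'}w(h)\overline{w(h')}\,\psi\Big(\frac{th-t'h'}T\Big)e\big(\vartheta(th-t'h'-a(t-t'))\big).
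\]
Write $h=mn'$ and $h'=m'n$. The integral over $\mathfrak m$ is the form $\cB$ of Lemma \ref{l7}, with $U(m,n)=\alpha_m\overline{\beta_n}$. It is $\ll TXL^{2+A/2-B}\le TXL^{-A}$.

It remains to show that $\mathcal G(\vartheta)\ll\varpi T^2X$ when $\vartheta=c/s+\zeta/T$, $s\le R$, $|\zeta|\le2R$. For fixed $t,t'$, each $h$ is paired with $O(1)$ values of $h'$, and conversely. By \eqref{triv} we may therefore drop the condition $(t,t')=1$ and replace $\alpha$ by $\alpha'$. Split the six variables into classes modulo $s$. We obtain at most $R^6$ sums
\begin{equation}\label{maj}
\sum_{u,u'}F_1(u)\overline{F_2(u')}\,\psi_1\Big(\frac{u-u'}T\Big),\qquad\psi_1(v)=\psi(v)e(\zeta v).
\end{equation}
Each $F_i$ is the convolution of a sequence on $\cT$ bounded by $1$ with restrictions of $\beta$ and $\alpha'$ to residue classes. It is supported in $(TX,8TX]$. Write $\widetilde F(\nu)=\sum F(u)u^{i\nu}$.

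Put $v_1=X\log(u/u')$ and $v_2=\log(u'/(TX))$. The weight in \eqref{maj} equals
\[
\Psi(v_1,v_2)=\psi_1\big(Xe^{v_2}(e^{v_1/X}-1)\big)\chi(v_2),
\]
where $\chi$ is a fixed smooth function of compact support, equal to $1$ on $[0,\log8]$. The function $\Psi$ has bounded support, and its derivatives of order $j$ are $O_j(R^j)$. By Fourier inversion, for each fixed $j$ the sum \eqref{maj} is
\[
\ll\iint\frac{|\widetilde F_1(Xz_1)\widetilde F_2(Xz_1-z_2)|}{(1+|z_1|/R)^j(1+|z_2|/R)^j}\,dz_1\,dz_2.
\]
For large $j$ the part with $\max|z_i|>x^{1/2}$ is negligible. It thus suffices to prove that
\begin{equation}\label{mv}
\int_{\mathcal I}|\widetilde F_i(\nu)|^2\,d\nu\ll\varpi T^2X^2
\end{equation}
for every interval $\mathcal I\subset[-x^2,x^2]$ of length $X$.

We argue in the manner of Matom\"aki and Radziwi{\l}{\l} \cite{MR}. Let $\widetilde\gamma$ be the factor of $\widetilde F_i$ that comes from $\cT$. The points where $|\widetilde\gamma|\le T/Z$ contribute $O(T^2Z^{-2}X^2L^{O(1)})$, by the mean value theorem for Dirichlet polynomials and \eqref{triv}.

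For the other points take $j=\lceil2L/\log T\rceil\ll L/(\log L)^2$. The coefficients of $\widetilde\gamma^{\,j}$ are at most $(rj)!$ in absolute value, so the mean value theorem gives
\[
\int_{-x^2}^{x^2}|\widetilde\gamma|^{2j}\,d\nu\ll(rj)!\,(2T)^{2j}.
\]
These points therefore have measure $\ll(rj)!\,(2Z)^{2j}=x^{o(1)}$. At each of them $\widetilde F_i\ll TXx^{-\delta}$, by the uniformity of $\alpha$. This proves \eqref{mv}, and with it Theorem \ref{t4}. \qed

\section{Concluding Remarks}

Theorem \ref{t2} concerns one fixed class. The Elliott--Halberstam conjecture takes a maximum over the classes, and \cite{GS} allows $a$ to grow with $Q$; neither feature is obtained here. Our argument depends upon the sum over moduli being a convolution evaluated at $h-a$. Does \eqref{EH} persist when the class may vary with the modulus?

For functions in the unit disc, the error in Theorem \ref{t1} is of the right size up to the factor $L^\eps$. No such claim is made for larger functions. Can the factor $\Theta(f)$ be removed?

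\end{document}
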